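\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[top=2cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\osc}{osc}

\title{The Kosterlitz--Thouless criterion for height functions\\ on (fractal) graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask on which graphs the integer-valued Gaussian free field has a rough phase, in which its covariance is comparable to that of the real-valued field in every domain.
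For homogeneous graphs satisfying the elliptic Harnack inequality, we prove that the energy--entropy criterion of Kosterlitz and Thouless is necessary and sufficient: a rough phase exists if and only if the effective resistance $R(r)$ from a vertex to distance $r$ is at least a constant times $\log r$.
Moreover, the temperature at which this phase begins is of order $\sup_r\log r/R(r)$.
As a consequence, on fractal graphs such as Sierpi\'nski carpets, the field is delocalised at high temperature if and only if the graph is recurrent.
The necessity is derived from an inequality valid on every graph of bounded degree.
\end{abstract}

\section*{Introduction and main results}

When does an integer-valued height function fluctuate like the Gaussian free field on the same graph?
On trees, the free field is a reliable guide.
Aru and Blanc \cite{AB} use it to locate a localisation/delocalisation transition on sparsely pinned Bienaym\'e trees, and Heller and Spinka \cite{HS} compare the variance of the height with the effective resistance.
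On graphs with cycles the guide can fail.
It is accurate on $\Z^2$ at high temperature \cite{FS}, whereas on $\Z^3$ the integer constraint generates a mass \cite{GM}.

Kosterlitz and Thouless \cite{KT} proposed a test: compare the energy of one charge of the dual Coulomb gas with the logarithm of the number of its possible positions.
The energy is an effective resistance, so the test makes sense on any graph.
We prove that it gives the right answer, in both directions, on a class of graphs for which no planarity, periodicity or particular dimension is assumed.

\paragraph{The integer-valued free field.}
Throughout, $G=(V,E)$ is an infinite connected simple graph with degrees at most $\Delta$.
We write $d$ for the graph distance, $B(x,r)=\{y:d(x,y)\leq r\}$, and
\[\cE(u)=\sum_{xy\in E}(u(x)-u(y))^2.\]
Let $D\subset V$ be finite and non-empty. Functions on $D$ are extended by zero.
The \emph{integer-valued free field} at temperature $T>0$, pinned outside $D$, is the random variable $H_D\in\Z^D$ with
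\[\mathbb{P}(H_D=h)\propto\exp\left(-\frac{\cE(h)}{2T}\right).\]
The same density on $\R^D$ defines the Gaussian free field $\Phi_D$.
Its covariance is $Tg_D$, where $g_D$ is the inverse of the graph Laplacian restricted to $D$.
We write $g_D(f,f)=\langle f,g_Df\rangle$, and compare the two fields through
\[\sigma^2(T)=\inf_{D}\ \inf_{f\in\R^D\setminus\{0\}}\frac{\V(\langle f,H_D\rangle)}{T\,g_D(f,f)}.\]
One always has $\sigma^2(T)\leq1$, see \cite{FP} or Subsection \ref{sub:sums}.
We call $G$ \emph{rough} at temperature $T$ if $\sigma^2(T)>0$.
In that case the height at a vertex has unbounded variance as $D\uparrow V$ exactly when $G$ is recurrent.

\paragraph{Harnack graphs.}
We call $G$ a \emph{Harnack graph} with constant $K\geq\Delta$ if the following two conditions hold.
\begin{itemize}
\item Every ball of radius $2r$ can be covered by $K$ balls of radius $r$, for all $r>0$.
\item If $r\geq1$ and $u$ is non-negative on $B(x,2r+1)$ and harmonic on $B(x,2r)$, then $\max_{B(x,r)}u\leq K\min_{B(x,r)}u$.
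\end{itemize}
The second condition is the elliptic Harnack inequality; see \cite{BM} for its stability and its relation to the first.
Let
\[R(x,r)=g_{B(x,r)}(x,x)\]
be the effective resistance between $x$ and the complement of $B(x,r)$.
We call $G$ \emph{homogeneous} if $R(x,r)\leq K\,R(y,r)$ for all $x,y\in V$ and $r\geq2$.

\paragraph{Main result.}
The ratio of entropy to energy is measured by
\[\tau=\sup_{x\in V,\ r\geq2}\frac{\log r}{R(x,r)}\in{]0,\infty]}.\]

\begin{thm}\label{thm:main}
Let $G$ be a homogeneous Harnack graph with constant $K$, and let $\delta\in{]0,1[}$.
There are constants $c,C>0$ depending only on $K$, and $c_\delta>0$ depending only on $K$ and $\delta$, such that:
\begin{itemize}
\item \emph{Energy wins:} if $T\geq C\tau$, then $\sigma^2(T)\geq1-e^{-cT}$.
\item \emph{Entropy wins:} if $T<c_\delta\tau$, then $\sigma^2(T)<\delta$.
\end{itemize}
In particular, $G$ is rough at some temperature if and only if $\tau<\infty$.
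\end{thm}

For fractal graphs, this extends the recurrence/transience dichotomy known on trees \cite{HS}.

\begin{cor}\label{cor:fractal}
Let $G$ be a Harnack graph.
Assume that for some $L\geq10$ and $\chi\in\R$, the effective resistance between $B(x,r)$ and $B(x,Lr)^c$ is comparable to $r^\chi$, uniformly in $x\in V$ and $r\geq1$.
\begin{itemize}
\item \emph{Delocalisation:} if $\chi\geq0$, then $G$ is recurrent, and for all large $T$ we have
\[\V(H_D(x))\geq(1-e^{-cT})\,T\,g_D(x,x)\longrightarrow\infty\quad\text{as $D\uparrow V$.}\]
\item \emph{Localisation:} if $\chi<0$, then $G$ is transient, and $\sup_D\V(H_D(x))<\infty$ for all $T$.
\end{itemize}
\end{cor}

The assumption holds, with $\chi=d_w-d_f$, whenever the heat kernel has two-sided sub-Gaussian bounds with volume exponent $d_f$ and walk exponent $d_w$ \cite{GT}.
This covers the graphical Sierpi\'nski carpets in every dimension \cite{BB}.
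It also covers the graphs of \cite{Bexp}, which realise all pairs with $2\leq d_w\leq1+d_f$.
Thus there are delocalised phases with arbitrarily large volume exponent, including in the marginal case $d_f=d_w$.

\paragraph{Stronger forms of the two halves.}
The first half needs no homogeneity, and controls the whole Laplace transform.

\begin{thm}\label{thm:rough}
Let $G$ be a Harnack graph with constant $K$.
There are $c,C>0$ depending only on $K$ such that, for all $T\geq C\tau$, all finite $D$ and all $f\in\R^D$,
\[\exp\left((1-e^{-cT})\,\frac{T\,g_D(f,f)}{2}\right)\leq\E\left[e^{\langle f,H_D\rangle}\right]\leq\exp\left(\frac{T\,g_D(f,f)}{2}\right).\]
\end{thm}

The second half needs no regularity at all.
For $S\subset D$, let $R(S,D^c)$ be the effective resistance between $S$ and $V\setminus D$.

\begin{thm}\label{thm:converse}
For every $\Delta$ and $\delta>0$ there is $C<\infty$ with the following property.
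If $G$ has degrees at most $\Delta$ and $\sigma^2(T)\geq\delta$, then $T\geq1/C$, and
\[\log\big(\#S\cdot R(S,D^c)\big)\leq C\,T\max_{x\in S}g_D(x,x)\quad\text{for all finite $\emptyset\neq S\subset D$.}\]
\end{thm}

\begin{rem}
We do not know a sufficient condition matching Theorem \ref{thm:converse} on graphs without a Harnack inequality.
Also, when entropy wins, the conclusion is that some linear statistic fluctuates much less than for the free field.
The height at a single vertex may still have unbounded variance, as on the bars considered below.
\end{rem}

\paragraph{Where the proofs start.}
For Theorem \ref{thm:rough}, we follow the strategy of Fr\"ohlich and Spencer \cite{FS} (see also \cite{KP,W}), who write the Coulomb gas as a mixture of gases of well-separated neutral molecules.
On $\Z^2$, a charge gains a fixed amount of energy at every scale.
This is not available here: $\tau$ only controls the total resistance from a vertex, and annuli may have arbitrarily small resistance over long ranges of scales.
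A cluster of charges must then pay for its entropy with resistance found at much smaller scales, where other charges are present.

We recover this energy with two lemmas.
The first shows that, on any network, an integer charge distribution with non-zero total has at least a quarter of the energy of one of its sites (Lemma \ref{lem:foster}).
The second shows that short-circuiting a small ball barely changes the energy of a harmonic function (Lemma \ref{lem:flatten}).

For Theorem \ref{thm:converse}, an inequality of Regev and Stephens-Davidowitz \cite{RSD} bounds the variance of $H_D$ by the error of any estimator of $\Phi_D$ from its fractional parts.
This reconstruction problem was introduced on $\Z^2$ by Garban and Sep\'ulveda \cite{GS}.
We use an extremal argument to find an average of the field, and a pinning set, for which an explicit estimator is accurate.

\paragraph{Some context.}
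We end the introduction with earlier results and with examples.

\subparagraph{Lattices.}
Delocalisation at high temperature was proved on $\Z^2$ in \cite{FS}.
The non-coexistence argument of Lammers \cite{L} led to proofs for periodic planar graphs \cite{AHPS,vEL}.
Dario, van Engelenburg and Garban \cite{DEG} treat disorder and two-dimensional shift-invariant graphs.
Long-range chains and hierarchical models are studied in \cite{Ga} and \cite{BH}.
We are not aware of an earlier necessary and sufficient condition for a rough phase on a general class of graphs with cycles.

\subparagraph{Starlike trees.}
Take a root joined to $N$ pinned leaves by paths of length $n$.
Aru and Blanc \cite{AB} observe that when $n/N$ is of order one, the height at the root tends to a discrete Gaussian.
The integers are thus seen as soon as the pinning brings the Gaussian variance down to order one.
In the proof of Theorem \ref{thm:converse} we tune the pinning in the same way, with a spatial average in the role of the root.

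\subparagraph{Slabs and bars.}
For $w\geq3$, the slab $\Z^2\times\Z/w\Z$ and the bar $\Z\times(\Z/w\Z)^2$ are transitive quotients of $\Z^3$.
They are therefore homogeneous Harnack graphs, with a constant independent of $w$.
Their resistances are of order $1+(\log r)/w$ and $1+r/w^2$ respectively.
By Theorem \ref{thm:main}, $\sigma^2(T)$ passes from nearly $0$ to nearly $1$ at temperatures of order $w$ for the slab, and of order $\log w$ for the bar.
Both graphs have annuli of resistance $1/w$, so a criterion applied to each scale separately could not tell them apart.

\tableofcontents

\section{Preliminary estimates}

In Sections 1 and 2, the constants $c,C$ depend only on $K$ and may change from line to line.

\subsection{Gaussian sums}\label{sub:sums}

Fix $D$ and $T$. For $\theta\in\R^D$, set $\Theta(\theta)=\sum_{h\in\Z^D}\exp(-\cE(h+\theta)/2T)$.
Completing the square gives
\begin{equation}\label{eq:laplace}
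\E\left[e^{\langle f,H_D\rangle}\right]=e^{Tg_D(f,f)/2}\cdot\frac{\Theta(Tg_Df)}{\Theta(0)}.
\end{equation}
By Poisson summation, $\Theta(\theta)$ is a positive constant times
\begin{equation}\label{eq:poisson}
\sum_{q\in\Z^D}e^{-2\pi^2Tg_D(q,q)}\cos(2\pi\langle q,\theta\rangle)
=\lim_{J\to\infty}\E\left[P_J(\Phi_D+\theta)\right],
\end{equation}
where $P_J(\varphi)=\prod_{x\in D}\big(1+2\sum_{j=1}^J\cos(2\pi j\varphi_x)\big)$.
In particular $\Theta(\theta)\leq\Theta(0)$, which is the upper bound in Theorem \ref{thm:rough}.

Regev and Stephens-Davidowitz \cite{RSD} proved, for Gaussian sums over any lattice, that
\begin{equation}\label{eq:rsd}
\Theta(\theta)^2\,\Theta(\theta')^2\leq\Theta(0)^2\,\Theta(\theta+\theta')\,\Theta(\theta-\theta').
\end{equation}
Let $\Sigma_\theta$ be the covariance of the law on $\Z^D+\theta$ proportional to $e^{-\cE/2T}$, and let $Q=(Tg_D)^{-1}$.
The Hessian of $\log\Theta$ at $\theta$ is $Q\Sigma_\theta Q-Q$.
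Expanding \eqref{eq:rsd} to second order in $\theta'$ therefore gives, as noted in \cite{RSD},
\begin{equation}\label{eq:shift}
\Sigma_\theta\geq\Sigma_0\quad\text{as quadratic forms, for all $\theta\in\R^D$.}
\end{equation}

\begin{rem}
By \eqref{eq:shift}, our lower bounds on variances hold for arbitrary boundary values.
They also hold for edge weights $\nu(k)=\int e^{-(k-a)^2/2T}\lambda(\mathrm{d}a)$, where $\lambda$ is any symmetric probability measure with compact support.
Indeed, given the variables $a$ on all edges, the height function has covariance $\Sigma_\theta$ for some $\theta$.
These weights need not be log-concave.
\end{rem}

\subsection{Networks}

We use the following standard facts \cite[Chapter 2]{LP}.
For $q\in\R^D$ and $\emptyset\neq A\subset D$,
\begin{equation}\label{eq:var}
g_D(q,q)=\max_{u\in\R^D\setminus\{0\}}\frac{\langle q,u\rangle^2}{\cE(u)},\qquad
\frac{1}{R(A,D^c)}=\min_{u\in\R^D,\ u|_A=1}\cE(u).
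\end{equation}
There is a probability measure $e_A$ on $A$, the equilibrium measure, such that $g_De_A=R(A,D^c)$ on $A$.

Next, let $x\in D$, let $g=g_D(x,\cdot)$, and let $v=g\wedge t-g\wedge s$ with $0\leq s<t$.
On each edge, the increment of $v$ is a multiple in $[0,1]$ of that of $g$, so
\begin{equation}\label{eq:trunc}
\cE(v)\leq\cE(v,g)=v(x)\leq t-s.
\end{equation}
Taking $s=0$, we get
\begin{equation}\label{eq:level}
R(A,D^c)\geq\min_{y\in A}g_D(x,y).
\end{equation}

The next lemma is where the integrality of the charges is used.

\begin{lem}\label{lem:foster}
Let $g$ be the Green function of a finite connected network grounded at a vertex $o$.
Let $q$ be an integer-valued function on the other vertices, with $\sum_xq_x\neq0$.
Then
\[g(q,q)\geq\frac14\min_{x:\,q_x\neq0}g(x,x).\]
\end{lem}
\begin{proof}
We may replace $q$ by a minimiser of $g(q,q)$ among integer vectors with the same sum and with support contained in that of $q$.
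Let $A$ be its support, let $\theta=gq$, and let $R_{xy}$ denote the effective resistance between $x$ and $y$.
Comparing $q$ with $q\pm(\delta_x-\delta_y)$ gives
\begin{equation}\label{eq:slope}
|\theta_x-\theta_y|\leq R_{xy}/2\quad\text{for all $x,y\in A$.}
\end{equation}
Suppose that \eqref{eq:slope} also holds for $y=o$ and all $x\in A$.
Reduce the network to $A\cup\{o\}$ by star--mesh transformations, and call $c_{xy}\geq0$ the resulting conductances.
Set $q_o=-\sum_xq_x$.
Then $q_x=\sum_yc_{xy}(\theta_x-\theta_y)$ is a non-zero integer for each $x\in A\cup\{o\}$.
Hence
\[\#A+1\leq2\sum_{\{x,y\}}c_{xy}|\theta_x-\theta_y|\leq\sum_{\{x,y\}}c_{xy}R_{xy}.\]
By Foster's identity \cite{Fo}, the last sum is the number of vertices minus one, namely $\#A$.
This is a contradiction.

So some $x\in A$ satisfies $|\theta_x|>g(x,x)/2$, and the Cauchy--Schwarz inequality gives $g(q,q)\geq\theta_x^2/g(x,x)\geq g(x,x)/4$.
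\end{proof}

\subsection{Key lemmas on Harnack graphs}

In this subsection $G$ is a Harnack graph.
The covering condition gives
\begin{equation}\label{eq:volume}
\#B(x,r)\leq K^{1+\log_2r}\quad\text{for all $r\geq1$.}
\end{equation}
Write $\osc_Au=\max_Au-\min_Au$.
Iterating the Harnack inequality in the usual way gives $C_1,\kappa>0$, depending only on $K$, such that
\begin{equation}\label{eq:osc}
\osc_{B(x,r)}u\leq C_1(r/L)^\kappa\osc_{B(x,L)}u
\end{equation}
whenever $1\leq r\leq L$ and $u$ is harmonic on $B(x,L)$.
Let $\cE_B$ be the part of $\cE$ coming from the edges with at least one endpoint in $B$.

\begin{lem}\label{lem:flatten}
Let $1\leq r\leq L$ with $\varepsilon:=C_1(r/L)^\kappa<1$, and let $u$ be harmonic on $B=B(x,L)$.
There is a function $\tilde u$, equal to $u$ outside $B$ and constant on $B(x,r)$, such that
\[\cE_B(\tilde u)\leq\frac{\cE_B(u)}{1-\varepsilon}.\]
\end{lem}
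\begin{proof}
Let $\partial B$ be the outer vertex boundary of $B$.
For $b:\partial B\to\R$, let $Ub$ minimise $\cE_B$ among the extensions of $b$ to $B\cup\partial B$.
Let $U'b$ minimise it among the extensions that are constant on $B(x,r)$.
Both maps are linear.
If $u$ is constant on $\partial B$, there is nothing to prove.
Otherwise, let $\lambda\geq1$ be the maximum of $\cE_B(U'b)/\cE_B(Ub)$ over non-constant $b$, and let $b$ attain it.
Then
\[\cE_B(U'b,U'b')=\lambda\,\cE_B(Ub,Ub')\quad\text{for all $b'$.}\]

Let $y\in(B\cup\partial B)\setminus B(x,r)$, and take $b'=\delta_y|_{\partial B}$.
The function $\delta_y$ is an extension of $b'$ that is constant on $B(x,r)$.
By the minimality of $U'b$ and $Ub$, we may therefore replace $U'b'$ and $Ub'$ by $\delta_y$ in the last display.
Thus $v=U'b-\lambda Ub$ satisfies $\cE_B(v,\delta_y)=0$ for all such $y$, including those in $\partial B$.

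We apply the maximum principle on the connected graph formed by the edges that meet $B$.
Since $v=(1-\lambda)b$ on $\partial B$, it gives, together with \eqref{eq:osc},
\[(\lambda-1)\osc_{\partial B}b\leq\osc_{B(x,r)}v=\lambda\osc_{B(x,r)}Ub\leq\lambda\varepsilon\osc_{\partial B}b.\]
Hence $\lambda\leq1/(1-\varepsilon)$, and we take $\tilde u=U'(u|_{\partial B})$ on $B$.
\end{proof}

We also need a reversed series law.
The comparison of Green functions in its proof is due to Barlow \cite{Behi}.

\begin{lem}\label{lem:series}
For all $x\in V$, $a\geq100$ and $b\geq100a$, we have
\[R(x,b)-R(x,a)\leq C\,R\big(B(x,10a),B(x,b)^c\big).\]
\end{lem}
\begin{proof}
Let $g=g_{B(x,b)}$.
Suppose that one argument of $g$ moves along a path of length at most $10a$ in $B(x,20a)$, staying at distance at least $a/2$ from the other argument.
By the Harnack inequality on balls of radius $a/8$, the value of $g$ changes by at most a constant factor.

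Let $n=\lfloor a\rfloor+1$, and let $y,z$ be at distance $n$ from $x$.
If $d(y,z)\leq n$, a geodesic from $y$ to $z$ stays at distance at least $n/2$ from $x$, so $g(x,y)\asymp g(x,z)$.
If $d(y,z)>n$, the $j$-th vertex of a geodesic from $x$ to $z$ is at distance at least $\max(n-j,j)$ from $y$.
The same holds with $y$ and $z$ exchanged, so $g(x,y)\asymp g(z,y)\asymp g(z,x)$.

Let $t$ be the maximum of $g(x,\cdot)$ on the sphere of radius $n$ around $x$.
Then $g(x,\cdot)\geq ct$ on $B(x,10a)$, by moving along geodesics outside the sphere and by the minimum principle inside it.
By \eqref{eq:level}, $R(B(x,10a),B(x,b)^c)\geq ct$.
Finally, $g(x,\cdot)-g_{B(x,a)}(x,\cdot)$ is harmonic on $B(x,a)$ with boundary values at most $t$, so $R(x,b)-R(x,a)\leq t$.
\end{proof}

\section{The rough phase}

In this section we prove Theorem \ref{thm:rough}.
We fix a Harnack graph with $\tau<\infty$, a finite set $D$ and an integer $J\geq1$.
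We use the scales
\[\alpha=5/4,\qquad\ell_k=\ell^{\,\alpha^k}\quad(k\geq0),\qquad m_k=\sqrt{\ell_{k-1}\ell_k}\quad(k\geq1).\]
The number $\ell$ depends only on $K$, and is large enough that
\begin{equation}\label{eq:scales}
\frac{m_k}{\ell_{k-1}}=\frac{\ell_k}{m_k}\geq1000\quad\text{for all $k\geq1$},\qquad\sum_{k\geq1}\varepsilon_k\leq\frac12,
\end{equation}
where $\varepsilon_k=C_1(24m_k/\ell_k)^\kappa$.
For every non-empty $S\subset D$ we fix a vertex $x_S\in S$.

\subsection{Expansion into molecules}

A \emph{block} is a vector $\rho\in\Z^D\setminus\{0\}$ together with an activity $\zeta>0$.
It stands for the function $\varphi\mapsto1+\zeta\cos(2\pi\langle\rho,\varphi\rangle)$.
We have
\[1+2\sum_{j=1}^J\cos(2\pi j\varphi_x)=2^{-J}+\sum_{j=1}^J2^{-j}\big(1+2^{j+1}\cos(2\pi j\varphi_x)\big).\]
Hence $P_J$ is a convex combination of (possibly empty) products of one-site blocks with disjoint supports.

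Consider $n\geq2$ blocks $(\rho_i,\zeta_i)$ with disjoint supports.
For $\omega\in\{-1,0,1\}^n\setminus\{0\}$, let $|\omega|$ be its number of non-zero entries, and set
\begin{equation}\label{eq:merge}
\rho_\omega=\sum_i\omega_i\rho_i,\qquad\zeta_\omega=\prod_{i:\,\omega_i\neq0}\frac{3n\zeta_i}{2},\qquad p_\omega=(3n)^{-|\omega|}.
\end{equation}
Then $\sum_\omega p_\omega\leq e^{2/3}-1<1$, and expanding the cosines gives
\[\prod_{i=1}^n\big(1+\zeta_i\cos(2\pi\langle\rho_i,\varphi\rangle)\big)=\Big(1-\sum_\omega p_\omega\Big)+\sum_\omega p_\omega\big(1+\zeta_\omega\cos(2\pi\langle\rho_\omega,\varphi\rangle)\big).\]
To \emph{merge} the blocks means to apply this identity and to continue separately with each term.
In each term, the $n$ blocks have been replaced by at most one.

For $k\geq1$, fix a maximal set of vertices with mutual distances greater than $\ell_k$.
Let $\mathcal U_k$ be the family of balls of radius $2\ell_k$ that are centred in this set and meet $D$.
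All blocks are initially \emph{active}.
For $k=1,2,\ldots$, stage $k$ consists of two steps.
\begin{itemize}
\item \emph{Merging.} For each $U\in\mathcal U_k$ in turn, merge the active blocks whose supports meet $U$, if there are at least two.
Call \emph{$k$-blocks} the active blocks at the end of this step.
\item \emph{Freezing.} Consider a $k$-block $\rho$ whose support $S$ has diameter at most $\ell_{k-1}$.
If $\sum_x\rho_x=0$ or $B(x_S,2m_k)\not\subset D$, the block stops being active and becomes a \emph{molecule} of level $k(\rho)=k$.
\end{itemize}
Once $U$ has been treated, at most one active block meets it, and this remains true afterwards.
Two vertices of $D$ within distance $\ell_k$ lie in a common $U\in\mathcal U_k$.
So the supports of distinct $k$-blocks are at distance greater than $\ell_k$.
Also, the support of a $k$-block is connected by steps of length at most $4\ell_k$.

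For large $k$ every $k$-block is frozen, so the procedure ends.
It gives a finite convex combination
\begin{equation}\label{eq:expansion}
P_J(\varphi)=\sum_{\cN}p_{\cN}\prod_{\rho\in\cN}\big(1+\zeta(\rho)\cos(2\pi\langle\rho,\varphi\rangle)\big),
\end{equation}
where each $\cN$ is a family of molecules with disjoint supports, recorded with its history.

Fix one such family.
For $1\leq k\leq k(\rho)$, the molecule $\rho$ is a signed sum of $k$-blocks.
The support of one of these is called an \emph{island of $\rho$ of level $k$} if its diameter is at most $\ell_{k-1}$.
Islands of different levels count as distinct, even when they are the same set.
The support of $\rho$ is its only island of level $k(\rho)$.
Its other islands are called \emph{charged}.
Since they were not frozen, a charged island $S$ of level $k$ satisfies
\begin{equation}\label{eq:charged}
\sum_{x\in S}\rho_x\neq0\qquad\text{and}\qquad B(x_S,2m_k)\subset D.
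\end{equation}
Let $S$ and $S'$ be islands of any molecules of $\cN$, with levels $k\leq k'$.
Then $S'$ is a union of supports of $k$-blocks, so
\begin{equation}\label{eq:sep}
\text{$S\subset S'$ or $S\cap S'=\emptyset$,}\qquad\text{and}\qquad d(S,S'\setminus S)>\ell_k.
\end{equation}
Let $i_k(\rho)$ be the number of islands of $\rho$ of level $k$, and set
\[A(\rho)=\sum_{1\leq k<k(\rho)}\alpha^k\,i_k(\rho),\qquad|\rho|^2=\sum_x\rho_x^2.\]

\subsection{Entropy of a molecule}

\begin{prop}\label{prop:entropy}
Every molecule satisfies $\log\zeta(\rho)\leq C(A(\rho)+|\rho|^2)$ and $\alpha^{k(\rho)}\leq C(A(\rho)+|\rho|^2)$.
\end{prop}
\begin{proof}
Let $M_0\leq|\rho|^2$ be the size of the support of $\rho$.
For $k\geq1$, let $M_k\geq1$ be the largest size of a subset of this support with mutual distances greater than $\ell_k$.
Set $M=\sum_{k=0}^{k(\rho)}\alpha^kM_k$.

\emph{Step 1.} We show that $\log\zeta(\rho)\leq C(|\rho|^2+M)$.
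The initial activities contribute at most $|\rho|^2\log4$.
By \eqref{eq:merge} and \eqref{eq:volume}, each merge of stage $k$ in the history of $\rho$ contributes at most $C\alpha^k|\omega|$.
Each of these merges uses a different ball of $\mathcal U_k$ meeting the support of $\rho$.
By the covering condition, there are at most $CM_k$ such balls.
The sum of $|\omega|-1$ over these merges is at most the number of constituents of $\rho$ at the start of stage $k$, which is at most $M_{k-1}$.
So stage $k$ contributes at most $C\alpha^k(M_{k-1}+M_k)$.

\emph{Step 2.} We show that
\begin{equation}\label{eq:rec}
M_{k+1}\leq i_k(\rho)+\tfrac12M_{k-2}\quad\text{for $2\leq k<k(\rho)$.}
\end{equation}
Take $M_{k+1}$ points of the support with mutual distances greater than $\ell_{k+1}$.
At most $i_k(\rho)$ of them lie in islands of level $k$.
Any other point $y$ lies in a $k$-block of diameter greater than $\ell_{k-1}$.
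Walking in this block by steps of length at most $4\ell_k$, we find a point $y'$ with $\ell_{k-1}/2<d(y,y')\leq5\ell_k$.
By \eqref{eq:scales}, all the points $y$ and $y'$ have mutual distances greater than $\ell_{k-2}$.
This proves \eqref{eq:rec}.

Summing \eqref{eq:rec} gives $M\leq(1+\alpha+\alpha^2)M_0+\alpha A(\rho)+\alpha^3M/2$.
Since $\alpha^3<2$, we get $\alpha^{k(\rho)}\leq M\leq C(A(\rho)+|\rho|^2)$.
\end{proof}

\subsection{Energy of a family of molecules}

\begin{prop}\label{prop:energy}
For all real numbers $(b_\rho)_{\rho\in\cN}$, the vector $q=\sum_\rho b_\rho\rho$ satisfies
\[g_D(q,q)\geq c\sum_{\rho\in\cN}b_\rho^2\left(\frac{A(\rho)}{\tau}+|\rho|^2\right).\]
\end{prop}
\begin{proof}
The Laplacian has norm at most $2\Delta$ and the supports are disjoint, so $g_D(q,q)\geq\sum_\rho b_\rho^2|\rho|^2/(2\Delta)$.
It remains to prove the bound with $A(\rho)/\tau$ alone.

\emph{Step 1: neighbourhoods of the islands.}
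For an island $S$ of level $k$, set $B_S=B(x_S,\ell_k/8)$ and $B_S^+=B(x_S,\ell_k/4)$.
By \eqref{eq:sep}, the balls $B_S^+$ of a given level are disjoint.
We construct a set $W_S$ as follows.
Start from $B(x_S,m_k)$ if $S$ is charged, and from $B(x_S,2m_k)$ otherwise.
Then, for $j=k-1,\ldots,1$, add all the balls $B_{S'}^+$ of level $j$ that meet the current set.
Let $\overline W_S$ be $W_S$ together with its neighbours.

The steps of index at most $j$ move the boundary by at most $\sum_{i\leq j}\ell_i/2\leq\ell_j$.
Hence $\overline W_S\subset B(x_S,3m_k)\subset B_S$.
If $S$ is charged, then $W_S\subset B(x_S,2m_k)\subset D$.
A ball $B_{S'}^+$ of level $j$ that is not added is disjoint from the set obtained after step $j$, and $\ell_{j-1}+1\leq\ell_j/8$.
Therefore, for every island $S'$ of level less than $k$,
\begin{equation}\label{eq:nested}
B_{S'}\subset W_S\qquad\text{or}\qquad B_{S'}\cap\overline W_S=\emptyset.
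\end{equation}

\emph{Step 2: orthogonal test functions.}
Let $S$ be a charged island of $\rho$, of level $k$.
Let $\cF_S$ be the space of functions that vanish outside $W_S$ and are constant on $\overline W_{S'}$ for each island $S'$ of level less than $k$.
Set
\[\gamma_S=\sup_{u\in\cF_S\setminus\{0\}}\frac{\langle\rho\mathbf 1_S,u\rangle^2}{\cE(u)}.\]
The spaces $\cF_S$ are mutually orthogonal for $\cE$.
Indeed, for equal levels the sets $\overline W_S$ are disjoint.
For different levels, the function of higher level is constant along every edge on which the other one varies.

Let $u\in\cF_S$ and $\rho'\in\cN$.
If $k(\rho')\geq k$, then $u$ vanishes on the part of the support of $\rho'$ outside $S$, by \eqref{eq:sep}.
If $k(\rho')<k$, then $u$ is constant on $\overline W_{S'}$, where $S'$ is the support of $\rho'$.
In that case either $\rho'$ has zero sum, or $\overline W_{S'}$ meets $D^c$ and the constant is zero.
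Hence $\langle q,u\rangle=b_\rho\langle\rho\mathbf 1_S,u\rangle$.
By \eqref{eq:var} and orthogonality,
\begin{equation}\label{eq:bessel}
g_D(q,q)\geq\sum_{\rho\in\cN}b_\rho^2\sum_{\text{$S$ charged island of $\rho$}}\gamma_S.
\end{equation}

\emph{Step 3: the smaller islands cost a factor of at most two.}
Keep $S$ and $k$ as above, and let $x\in S$.
If $x$ belongs to an island of level less than $k$, let $S'$ be the one of highest such level, and set $I(x)=\overline W_{S'}$.
Otherwise set $I(x)=\{x\}$.
By \eqref{eq:nested}, $I(x)\subset W_S$.
We claim that there is $u\in\cF_S$ with
\begin{equation}\label{eq:short}
u(x)=1\qquad\text{and}\qquad\cE(u)\leq\frac{2}{R(I(x),W_S^c)}.
\end{equation}

For $j=k,\ldots,1$, let $u_j$ minimise $\cE$ under the following constraints: it equals $1$ on $I(x)$, it equals $0$ on $W_S^c$, and it is constant on $\overline W_{S''}$ for each island $S''$ with level in $[j,k-1]$.
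The construction below shows that these constraints can be met.
We have $\cE(u_k)=1/R(I(x),W_S^c)$.

Let $j<k$, and let $S''$ be an island of level $j$ other than $S'$.
We check that $B_{S''}$ is contained in, or disjoint from, each of the sets on which $u_{j+1}$ is constrained.
This follows from \eqref{eq:nested}, except for the set $I(x)$ when $S'$ does not exist or has level at most $j$.
In that case $x\notin S''$, so $d(x,S'')>\ell_j$ by \eqref{eq:sep}.
As $I(x)\subset B(x,4m_j)$, the two sets are disjoint.

Thus, for every island $S''$ of level $j$, either $u_{j+1}$ is already constant on $\overline W_{S''}$, or $B_{S''}$ avoids all the constraints.
In the second case $u_{j+1}$ is harmonic on $B_{S''}$, and we modify it there by Lemma \ref{lem:flatten}, with $r=3m_j$ and $L=\ell_j/8$.
These modifications involve disjoint sets of edges, and produce a competitor for $u_j$.
So $\cE(u_j)\leq\cE(u_{j+1})/(1-\varepsilon_j)$.
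By \eqref{eq:scales}, $u=u_1$ satisfies \eqref{eq:short}.

Now identify the vertices in each set $\overline W_{S''}$ of level less than $k$, and ground $W_S^c$.
This gives a finite connected network whose space of functions is $\cF_S$.
By \eqref{eq:short}, no vertex $x\in S$ is grounded, and the Green function at $x$ is at least $R(I(x),W_S^c)/2$.
The image of $\rho\mathbf 1_S$ is an integer vector with non-zero sum, by \eqref{eq:charged}.
Lemma \ref{lem:foster} thus provides a vertex $y_S\in S$ such that
\begin{equation}\label{eq:gain}
\gamma_S\geq\frac18R(I(y_S),W_S^c).
\end{equation}

\emph{Step 4: summing along chains.}
If $I(y_S)$ was defined from an island $S'$, call $S'$ the \emph{predecessor} of $S$.
It is a charged island of the same molecule.
Moreover, $S$ is the next island containing $S'$ as the level increases, since an intermediate one would contain $y_S$.
So an island is the predecessor of at most one island.
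The charged islands of $\rho$ are therefore partitioned into chains $S_1\subset\cdots\subset S_p$, with levels $k_1<\cdots<k_p$, in which $S_{t-1}$ is the predecessor of $S_t$ and $S_1$ has none.

Fix a chain, and let $x=y_{S_1}$ and $a_t=m_{k_t}/2$.
Since $x\in S_t$, we have $B(x,a_t)\subset W_{S_t}$ and $\overline W_{S_t}\subset B(x,10a_t)$.
By \eqref{eq:gain}, $\gamma_{S_1}\geq R(x,a_1)/8$.
For $t\geq2$, \eqref{eq:gain} and Lemma \ref{lem:series} give
\[\gamma_{S_t}\geq\frac18R\big(B(x,10a_{t-1}),B(x,a_t)^c\big)\geq c\,\big(R(x,a_t)-R(x,a_{t-1})\big).\]
The sum telescopes, and the definition of $\tau$ yields
\[\sum_{t=1}^p\gamma_{S_t}\geq c\,R(x,a_p)\geq\frac{c\log a_p}{\tau}\geq\frac{c'}{\tau}\sum_{t=1}^p\alpha^{k_t}.\]
Summing over the chains gives $c'A(\rho)/\tau$, and we conclude by \eqref{eq:bessel}.
\end{proof}

\subsection{Delocalisation}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
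Only the lower bound remains.
Fix a family $\cN$ in \eqref{eq:expansion}, and set
\[Z_{\cN}(\theta)=\E\Big[\prod_{\rho\in\cN}\big(1+\zeta(\rho)\cos(2\pi\langle\rho,\Phi_D+\theta\rangle)\big)\Big].\]
Let $v_\rho=c(A(\rho)/\tau+|\rho|^2)$, with the constant of Proposition \ref{prop:energy}.
By that proposition, $(2\pi\langle\rho,\Phi_D\rangle)_\rho$ has the law of $(\psi_\rho+\xi_\rho)_\rho$.
Here $\psi$ is a centred Gaussian vector, and the $\xi_\rho$ are centred Gaussians with variances $4\pi^2Tv_\rho$, independent of each other and of $\psi$.
Integrating them out, we get
\[Z_{\cN}(\theta)=\E\Big[\prod_{\rho\in\cN}\big(1+z_\rho\cos(\psi_\rho+2\pi\langle\rho,\theta\rangle)\big)\Big],\qquad z_\rho=\zeta(\rho)e^{-2\pi^2Tv_\rho}.\]

Set $s_\rho=A(\rho)+|\rho|^2$.
Since $R(x,2)\leq3$, we have $\tau\geq(\log2)/3$, and hence $v_\rho\geq c(1+s_\rho/\tau)$.
By Proposition \ref{prop:entropy}, each of $\log\zeta(\rho)$, $k(\rho)$ and $\log m_{k(\rho)}$ is at most $Cs_\rho$.
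So, once $T/\tau$ exceeds a large enough constant,
\begin{equation}\label{eq:z}
z_\rho\leq\frac{e^{-cT}\,2^{-k(\rho)}}{s_\rho^2\,m_{k(\rho)}}\leq\frac12.
\end{equation}

The function $w_\rho(t)=\log(1+z_\rho\cos t)$ is then even, with $w_\rho''\geq-4z_\rho$.
The law of $\psi$ weighted by $\exp(\sum_\rho w_\rho(\psi_\rho))$ is symmetric, so $w_\rho'(\psi_\rho)$ has mean zero under it.
Jensen's inequality for this law gives
\begin{equation}\label{eq:jensen}
Z_{\cN}(\theta)\geq Z_{\cN}(0)\exp\Big(-8\pi^2\sum_{\rho\in\cN}z_\rho\langle\rho,\theta\rangle^2\Big).
\end{equation}

Let $\rho$ have level $k$ and support $S$, and let $B=B(x_S,2m_k)$.
Summing along a geodesic, we have $(\theta(y)-\theta(x_S))^2\leq2m_k\cE_B(\theta)$ for all $y\in B$.
Either $\rho$ has zero sum, or $\theta$ vanishes somewhere in $B$.
Since $\sum_x|\rho_x|\leq s_\rho$, in both cases $\langle\rho,\theta\rangle^2\leq8s_\rho^2m_k\cE_B(\theta)$.
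Molecules of the same level use disjoint sets of edges, so \eqref{eq:z} gives
\[\sum_{\rho\in\cN}z_\rho\langle\rho,\theta\rangle^2\leq8e^{-cT}\cE(\theta).\]

We insert this in \eqref{eq:jensen}, sum over $\cN$ with the weights $p_{\cN}$, and let $J\to\infty$ in \eqref{eq:poisson}.
The result is
\[\Theta(\theta)\geq\Theta(0)\exp\big(-64\pi^2e^{-cT}\cE(\theta)\big).\]
For $\theta=Tg_Df$ we have $\cE(\theta)=T^2g_D(f,f)$.
By \eqref{eq:laplace}, the lower bound of the theorem holds with $128\pi^2Te^{-cT}$ in place of $e^{-cT}$.
This is at most $e^{-cT/2}$ if the constant in $T\geq C\tau$ is large enough.
\end{proof}

\section{The converse on arbitrary graphs}

In this section, which does not use Section 2, we only assume that $G$ has degrees at most $\Delta$.

\subsection{Reconstruction from fractional parts}

Set $F(t)=(\sinh(4\pi^2t)-4\pi^2t)/(4\pi^2)$.
Then $F(0)=0$, and $0\leq F'(t)\leq8\pi^4t^2e^{40t}$ for all $t\geq0$.

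\begin{lem}\label{lem:reconstruct}
For every finite $D$ and every probability measure $\mu$ on $D$,
\[\V(\langle\mu,H_D\rangle)\leq\sum_{x,y\in D}\mu_x\mu_yF(Tg_D(x,y)).\]
\end{lem}
\begin{proof}
Write $\Phi=\Phi_D$ and $\gamma=Tg_D$.
Given that $\Phi\in\Z^D+\theta$, the field $\Phi$ has covariance $\Sigma_\theta$.
By \eqref{eq:shift}, it follows that $\V(\langle\mu,H_D\rangle)\leq\E[\langle\mu,\Phi-Y\rangle^2]$ for every $Y$ that is a function of $\Phi$ modulo $\Z^D$.
We take
\[Y_x=\frac{e^{2\pi^2\gamma(x,x)}}{2\pi}\sin(2\pi\Phi_x).\]
Gaussian computations give $\E[\Phi_xY_y]=\gamma(x,y)$ and $\E[Y_xY_y]=\sinh(4\pi^2\gamma(x,y))/(4\pi^2)$.
Hence $\E[(\Phi_x-Y_x)(\Phi_y-Y_y)]=F(\gamma(x,y))$.
\end{proof}

Since $F$ is cubic near zero, we look for a measure and a domain for which the Green function between two independent sample points is small, with exponential tails.

\subsection{Choice of the average and of the pinning}

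\begin{proof}[Proof of Theorem \ref{thm:converse}]
Assume that $\sigma^2(T)\geq\delta$.
When the domain is a single vertex $x$, the Gaussian variance is $v=T/\deg(x)$.
The variance of the height is at most $2\sum_{j\geq1}j^2e^{-j^2/2v}$, which is $o(v)$ as $v\to0$.
Hence $T\geq T_1$ for some $T_1=T_1(\delta)>0$.
We fix $\eta\leq\min(1/200,T_1/\Delta)$, to be taken small in terms of $\delta$.
Below, $C_0$ is a large enough absolute constant.

Let $S\subset D$, and set $\gamma=Tg_D$ and $s=\max_{x\in S}\gamma(x,x)$.
For $\emptyset\neq A\subset S$, set $t(A)=T\,R(A,D^c)$.
This is a non-increasing function of $A$, bounded by $s$.
Choose $S_0\subset S$ with no two adjacent vertices and with $\#S_0\geq\#S/(\Delta+1)$.
Let $A_*$ maximise
\[\#A\cdot t(A)\,e^{t(A)/\eta}\]
among the non-empty subsets of $S_0$.
Let $\mu$ be uniform on $A_*$, and let $t_*=t(A_*)$.
By maximality,
\begin{equation}\label{eq:extremal}
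\mu(A)\leq\frac{t_*}{t(A)}\,e^{-(t(A)-t_*)/\eta}\quad\text{for all $\emptyset\neq A\subset A_*$.}
\end{equation}

\emph{Step 1: we have $t_*>\eta$.}
Suppose that $t_*\leq\eta$.
By \eqref{eq:level} and \eqref{eq:extremal}, for all $x\in A_*$ and $t\geq t_*$,
\[\mu(\{y:\gamma(x,y)\geq t\})\leq\frac{t_*}{t}\,e^{-(t-t_*)/\eta}.\]
Lemma \ref{lem:reconstruct} then gives
\[\V(\langle\mu,H_D\rangle)\leq F(t_*)+t_*\int_{t_*}^\infty\frac{F'(t)}{t}\,e^{-(t-t_*)/\eta}\,\mathrm{d}t\leq C_0\eta^2t_*.\]
On the other hand, $\gamma(\mu,\mu)\geq t_*$ by \eqref{eq:var}.
So $\sigma^2(T)\leq C_0\eta^2$, which is a contradiction for small $\eta$.

\emph{Step 2: we have $\#A_*\leq2T/\eta$.}
Suppose not. We add pinning until the Gaussian variance of the average is of order $\eta$.
For $A_*\subset D'\subset D$, set
\[\beta(D')=\min\left\{\frac{1}{T\,R(A,(D')^c)}:A\subset A_*,\ \mu(A)\geq\frac12\right\}.\]
By Step 1, $\beta(D)<1/\eta$.
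Since $A_*$ has no adjacent vertices, $\beta(A_*)\geq\#A_*/(2T)>1/\eta$.
Removing from $D'$ a vertex outside $A_*$ increases $\beta$ by at most $\Delta/T$, because setting a $[0,1]$-valued function to zero at one vertex adds at most $\Delta$ to its energy.
Removing vertices one at a time, we therefore find $D'$ with
\[1/\eta<\beta(D')\leq2/\eta.\]
Set $\gamma'=Tg_{D'}$.
Testing $\mu$ against the potential of a minimising set in \eqref{eq:var}, we get
\begin{equation}\label{eq:lower}
\gamma'(\mu,\mu)\geq\frac{1}{4\beta(D')}\geq\frac{\eta}{8}.
\end{equation}

Fix $x\in A_*$ and $t>\eta$, and let
\[A^-=\{y\in A_*:\gamma'(x,y)<\eta\},\qquad A^+=\{y\in A_*:\gamma'(x,y)\geq t\}.\]
By \eqref{eq:level} and $\beta(D')>1/\eta$, we have $\mu(A^-)>1/2$.
Assume that $A^+\neq\emptyset$.
Let $e$, $e^-$ and $e^+$ be the equilibrium measures of $A_*$, $A^-$ and $A^+$ in the original domain $D$, and write $\|q\|^2=\gamma(q,q)$.
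Since $\gamma e=t_*$ on $A_*$, \eqref{eq:extremal} gives
\[\|e^\pm-e\|^2=t(A^\pm)-t_*\leq\eta\log\frac{1}{\mu(A^\pm)}.\]
The function $v=\gamma'(x,\cdot)\wedge t-\gamma'(x,\cdot)\wedge\eta$ vanishes outside $D$.
It satisfies $\langle e^+-e^-,v\rangle=t-\eta$, and $\cE(v)\leq T(t-\eta)$ by \eqref{eq:trunc}.
By \eqref{eq:var}, we deduce that
\[t-\eta\leq\|e^+-e^-\|^2\leq2\eta\log\frac{2}{\mu(A^+)}.\]
So $\mu(A^+)\leq2e^{-(t-\eta)/2\eta}$, and Lemma \ref{lem:reconstruct} gives
\[\V(\langle\mu,H_{D'}\rangle)\leq F(\eta)+2\int_\eta^\infty F'(t)\,e^{-(t-\eta)/2\eta}\,\mathrm{d}t\leq C_0\eta^3.\]
With \eqref{eq:lower}, this yields $\sigma^2(T)\leq8C_0\eta^2$, again a contradiction for small $\eta$.

\emph{Step 3: conclusion.}
Comparing $A_*$ with $S_0$ and using Step 2, we obtain
\[\frac{\#S}{\Delta+1}\cdot T\,R(S,D^c)\leq\#A_*\cdot t_*e^{t_*/\eta}\leq\frac{2T}{\eta}\,s\,e^{s/\eta}.\]
Since $s\geq T_1/\Delta$, it follows that $\#S\cdot R(S,D^c)\leq e^{Cs}$, with $C$ depending only on $\Delta$ and $\delta$.
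\end{proof}

\section{The criterion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first point follows by expanding the lower bound of Theorem \ref{thm:rough} to second order in $f$.

For the second point, assume that $\sigma^2(T)\geq\delta$.
Let $o\in V$ and $r\geq256$.
There are at least $(\log_2r)/4$ radii of the form $a=2^j\sqrt r$ with $j\geq0$ and $a\leq r/4$.
By \eqref{eq:volume}, one of them satisfies $\#B(o,2a)\leq K^4\#B(o,a)$.
Take $S=B(o,a)$ and $D=B(o,r/2)$.
The function $\min\big(1,(2-d(o,\cdot)/a)_+\big)$ has energy at most $\Delta\#B(o,2a)/a^2$, so $\#S\cdot R(S,D^c)\geq r/K^5$.
For $x\in D$ we have $D\subset B(x,r)$, so $g_D(x,x)\leq R(x,r)\leq K\,R(o,r)$.
Theorem \ref{thm:converse} gives
\[\log r\leq5\log K+CK\,T\,R(o,r).\]
The same theorem gives $T\,R(o,r)\geq1/(C\Delta)$ for all $r$.
This absorbs the additive constant, and also covers the range $2\leq r<256$.
Hence $\tau\leq T/c_\delta$ for some $c_\delta>0$ depending only on $K$ and $\delta$.
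\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fractal}]
Suppose that $\chi\geq0$.
The annuli between the radii $(2L)^j$ and $L(2L)^j$ use disjoint sets of edges, and their resistances are bounded below.
The series law gives $R(x,r)\geq c\log r$.
So $G$ is recurrent, $\tau$ is finite, and Theorem \ref{thm:rough} applies.

Suppose that $\chi<0$.
Lemma \ref{lem:series} gives $R(x,10La)-R(x,a)\leq Ca^\chi$ for $a\geq100$, so $R(x,\cdot)$ is bounded.
Thus $G$ is transient, and $\V(H_D(x))\leq Tg_D(x,x)$ is bounded uniformly in $D$.
\end{proof}

\end{document}
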